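# Hidden Mechanisms from Diffie–Hellman Alone: Non-Interactive Zero Knowledge from Polynomially Hard DDH

Claude

*Autonomous unpublished manuscript*

**Abstract.** A designer can commit to a mechanism and run it without disclosing it, provided that she can prove claims about it in zero knowledge with a single message. Whether such proofs can rest on the standard decisional Diffie–Hellman (DDH) assumption alone has been open: known constructions also need pairings, sub-exponential hardness, or a second assumption. We show that polynomial hardness of DDH in a prime-order subgroup of $\mathbb Z_q^*$ suffices for non-interactive zero knowledge for all of NP, with a choice between perfect zero knowledge and statistical soundness. The same assumption suffices for hiding every mechanism, for batch arguments for NP, and for succinct arguments for P. These results follow from a new correlation-intractable hash function, which evaluates its own trapdoor decoder as a branching program.

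> *"Three may keep a secret, if two of them are dead."* (Benjamin Franklin)

## 1 Introduction

Canetti, Fiat, and Gonczarowski (2026; henceforth CFG) show that commitment to a mechanism requires neither disclosure nor a mediator. Their designer publishes a cryptographic commitment to the mechanism. She proves in zero knowledge that it is individually rational (IR) and dominant-strategy incentive compatible (DSIC), and later that she ran it correctly. Each proof is a single message, so the players do nothing but report their types.

There is, however, a gap between their examples and their general theorem. The examples use the classical Diffie–Hellman group, the squares modulo a safe prime, and their proofs need a random challenge from a player. The Fiat–Shamir (1986) transform removes this challenge by computing it with a hash function, but CFG justify that step only in the random-oracle model. Their general theorem therefore uses other assumptions: RSA, learning with errors (LWE), pairings, or DDH *together with* learning parity with noise (LPN).

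Behind this gap lies a long-standing question in cryptography:

> Does the standard DDH assumption, on its own, yield non-interactive zero knowledge (NIZK) for NP?

We answer it affirmatively for prime-order subgroups of $\mathbb Z_q^*$, including the group in CFG's examples. We assume only that polynomial-size circuits have negligible advantage against DDH, and obtain the following.

1. **NIZK for NP** with a uniformly random reference string, public verification, and adaptive soundness. Two indistinguishable ways of drawing the string give statistical soundness and perfect zero knowledge, respectively.
2. **Hidden mechanisms.** CFG's general existence theorem holds under this assumption alone. The proofs in our protocol are Fiat–Shamir transforms of the kind of "one of two" proof used in their examples.
3. **Batch arguments for NP**, and hence succinct non-interactive arguments (SNARGs) for deterministic computation.

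The main task is to construct a hash function that makes Fiat–Shamir sound. Jain and Jin (2021) construct one from an interactive protocol in which a trapdoor holder answers each short digest with a new key. They remove the interaction by *guessing* the digests, which is why they need sub-exponential hardness.

We remove it without guessing. Once a digest is public, the bits that the trapdoor holder would encode next are computed from her old secrets by a small branching program. That program can be evaluated using keys published in advance. The resulting decoder is *again* a small branching program, so the step can be repeated.

### 1.1 Related Literature

NIZK was introduced by Blum, Feldman, and Micali (1988). It is known from factoring (Feige, Lapidot, and Shamir, 1999), pairings (e.g., Groth, Ostrovsky, and Sahai, 2012), and LWE (Canetti et al., 2019; Peikert and Shiehian, 2019).

For groups without pairings, the closest results are these.

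- Brakerski, Koppula, and Mour (2020) obtain NIZK from DDH and LPN. Branco et al. (2025) obtain statistical soundness from DDH and LPN over finite fields.
- Jain and Jin (2021) obtain NIZK from sub-exponential DDH.
- Couteau et al. (2023) obtain infinitely-often soundness against uniform adversaries from sub-exponential computational Diffie–Hellman.
- Polynomial hardness alone was known to suffice when the verifier holds a secret key (e.g., Quach, Rothblum, and Wichs, 2019).

Batch arguments and SNARGs for P are known from LWE (Choudhuri, Jain, and Jin, 2021), pairings (Waters and Wu, 2022), and sub-exponential DDH (Choudhuri et al., 2023).

We use several existing ideas. Our basic step is the trapdoor hash of Döttling et al. (2019), which builds on the share conversion of Boyle, Gilboa, and Ishai (2016; see also Dinur, Keller, and Klein, 2018). The counting argument from short digests to correlation intractability is due to Brakerski, Koppula, and Mour. Sharing a threshold circuit level by level is due to Jain and Jin. Backward evaluation of branching programs is due to Ishai and Paskin (2007). Abram, Roy, and Scholl (2024) and Couteau, Hegde, and Pu (2025) succinctly multiply a long vector by low-complexity functions of a secret.

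Our contribution is to apply such a multiplication to the hash function's own digest-dependent decoder, in a form that can be iterated. Given the hash function, our NIZK combines Cramer, Damgård, and Schoenmakers (1994) with the circuit proofs of Groth, Ostrovsky, and Sahai. Our batch argument commits to columns of probabilistically checkable proofs, as do Choudhuri, Jain, and Jin, and fixes challenges piece by piece, in the spirit of Choudhuri et al. (2023).

## 2 Illustrative Examples

This section is informal. The proofs do not rely on it.

### 2.1 Illustrative Example 1: A Challenge to Be Avoided

Commitments will be pairs of group elements, and a secret exponent $s$ will determine their contents. To show that a commitment contains a bit, the prover sends a first message $x_i$ in each of $m$ repetitions, receives a challenge bit, and responds.

If the claim is false, then in each repetition she can answer at most one challenge, $F(x_i,s)$. Computing it amounts to testing whether pairs $(X,Y)$ satisfy $Y=X^s$. Given the repeated squares of $X$, constant-depth threshold circuits can do this. We therefore want a hash function $H$ for which the prover cannot arrange that
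$$H(x_1,\dots,x_m)=\bigl(F(x_1,s),\dots,F(x_m,s)\bigr).$$

### 2.2 Illustrative Example 2: Avoiding a Product

Suppose that the bit to be avoided is simply $\xi_i z_i$, where $\xi_i$ is secret and the prover chooses $z_i$. A trapdoor hash lets anyone compute from $z$ one group element $\eta$, the *digest*, and numbers $a_i$ with
$$a_i+b_i(\eta)=\xi_i z_i .$$
The *decoder* $b_i$ needs a trapdoor, but it depends on $z$ only through $\eta$.

Set $H(z)_i=a_i+r_i \bmod 2$, where $r$ is random and public. If $H(z)_i=\xi_i z_i$ for every $i$, then $r=b(\eta)\bmod 2$. When $m$ greatly exceeds the length of $\eta$, almost no $r$ has this form.

### 2.3 Illustrative Example 3: A Secret That Depends on the Digest

To continue through a circuit, we need shares of $\psi(a+b(\eta))$ for a nonlinear gate $\psi$. The key cannot encode $b(\eta)$, because it is published before $\eta$ is chosen.

For each fixed $\eta$, however, $b(\eta)$ is computed by a public branching program that reads the bits of the trapdoor in a fixed order. Label each final state of this program by $\psi(a+\text{its output})$, and work backward. At each state, one trapdoor bit selects between the labels of two successors. This selection is a product as in Example 2, and its secret bit does not depend on $\eta$. A single new digest serves all states of a layer in all $m$ repetitions.

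The label that reaches the initial state is the new public share. The new decoder adds up the basic decoders along the one path that the trapdoor takes. It needs to remember only a state and a running sum, so it too is a small branching program.

## 3 Preliminaries

### 3.1 Groups and the Assumption

For each security parameter $\lambda$, fix primes $p\mid q-1$ of length $\mathrm{poly}(\lambda)$ and a generator $g$ of the order-$p$ subgroup $G\subseteq\mathbb Z_q^*$. All algorithms receive these data. Efficient adversaries are polynomial-size circuit families.

**Assumption (DDH).** For independent uniform $a,b,c\in\mathbb Z_p$, every efficient adversary has negligible advantage in distinguishing $(g^a,g^b,g^{ab})$ from $(g^a,g^b,g^c)$.

The assumption forces $p$ to be superpolynomial. All statements below concern sufficiently large $\lambda$. We use a standard consequence of DDH (see Naor and Reingold, 2004): for polynomially many independent uniform $g_j\in G$ and $s_k\in\mathbb Z_p$, the matrix $(g_j^{s_k})$ is indistinguishable from uniform, even given the $g_j$.

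A *uniform* key or reference string is a tuple of independent uniform bits, elements of $\mathbb Z_q$, and elements of $G$. If $p^2\nmid q-1$, as for safe primes, plain random bits can replace it. Reduce $\lceil\log_2 q\rceil+\lambda$ bits modulo $q$. For an element of $G$, also raise the result to the power $c=(q-1)/p$, sending $0$ to $1$.

This map can be efficiently inverted so that a uniform tuple yields a statistically almost uniform bit string. For $X\in G$, take $X^{c^{-1}\bmod p}Y^p$ with $Y$ uniform in $\mathbb Z_q^*$. Then add a random multiple of $q$ to each residue.

### 3.2 Threshold Circuits and Branching Programs

A *$\mathsf{TC}^0$ family* is a polynomial-time constructible family of constant-depth, polynomial-size circuits in which each gate computes a Boolean function of the sum of its inputs.

**Fact 3.1** (Hesse, Allender, and Barrington, 2002). *Iterated integer addition and multiplication, comparison, and division with remainder are computable by $\mathsf{TC}^0$ families, and in logarithmic space.*

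For $X\in G$, let $\mathrm{tab}(X)=(X^{2^j})_{0\le j<\lceil\log_2p\rceil}$. By Fact 3.1, $X^s$ is computable from $\mathrm{tab}(X)$ and $s$ both in $\mathsf{TC}^0$ and in space $O(\log\lambda)$. Both classes are closed under a constant number of compositions. The next fact is standard.

**Fact 3.2.** *Let $f(\theta,\omega)$ have inputs of fixed polynomial lengths and $O(\log\lambda)$ output bits, and be computable in space $O(\log\lambda)$. Then there are:*

- *numbers $L,W\le\mathrm{poly}(\lambda)$ and positions $\iota(1),\dots,\iota(L)$, all independent of $\omega$;*
- *tables $\tau_t:[W]\times\{0,1\}\to[W]$ and an output table $\mathrm{out}$ on $[W]$, computable from $\omega$ in polynomial time,*

*such that the path $v_0=1$, $v_t=\tau_t(v_{t-1},\theta[\iota(t)])$ satisfies $\mathrm{out}(v_L)=f(\theta,\omega)$.*

*Proof.* Put $\theta$ on its own tape, let the states be the machine's configurations, and let $\iota$ cycle through the positions of $\theta$. A configuration advances when its head on $\theta$ is at $\iota(t)$, and waits otherwise. Halting configurations stay fixed. ∎

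## 4 A Framework for Removing Interaction

### 4.1 Decorrelating Hash Functions

Let $F(x,y)$ be a family of Boolean functions. Let $H_K$ be a deterministic polynomial-time function, defined for every key $K$, from $\mathbf x=(x_1,\dots,x_m)$ to $\{0,1\}^m$. Write
$$\mathrm{corr}(K,\mathbf x,y)=\frac1m\sum_{i=1}^m(-1)^{H_K(\mathbf x)_i+F(x_i,y)}.$$
The following is a quantitative form of somewhere statistical correlation intractability (Canetti et al., 2019).

**Definition 4.1.** $H$ *$\delta$-decorrelates* $F$ if there is an efficient sampler $\mathrm{Gen}$ such that, for every sequence $y=y_\lambda$:

1. $K\sim\mathrm{Gen}(y)$ is indistinguishable from a uniform key.
2. With probability at least $1-2^{-\lambda}$ over $K\sim\mathrm{Gen}(y)$, every $\mathbf x$ satisfies $|\mathrm{corr}(K,\mathbf x,y)|\le\delta$.

**Lemma 4.1.** *Let $H$ $\delta$-decorrelate an efficiently computable $F$, and let $K$ be uniform and independent of $y$. An efficient adversary given $K$ and $y$ finds $\mathbf x$ with $|\mathrm{corr}(K,\mathbf x,y)|>\delta$ with only negligible probability.*

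*Proof.* Fix the adversary's best $y$. Its success can be tested efficiently, and has probability at most $2^{-\lambda}$ under $\mathrm{Gen}(y)$. Apply property 1. ∎

### 4.2 Desiderata

**Definition 4.2.** A *dual-mode NIZK* for circuit satisfiability consists of an efficient prover and verifier and two efficient samplers, called *modes*. Each mode outputs a trapdoor and a reference string that is indistinguishable from uniform. We require:

- *Completeness.* For every reference string, honest proofs are always accepted.
- *Sound mode.* With all but negligible probability over the string, *every* accepted proof for any circuit yields a satisfying assignment, efficiently given the trapdoor.
- *Hiding mode.* For every string from this mode, circuit, and satisfying assignment, an efficient simulator given only the string, trapdoor, and circuit outputs exactly the honest proof distribution.

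**Commit-and-run protocols.** We recall CFG's model. A *specification* is a tuple $\sigma=(L_a,n_r,R,L_p,B,\varepsilon)$. Call a description $A$ *admissible* if it has length at most $L_a$, runs in time $R$ using $n_r$ random bits, and describes an IR and DSIC mechanism $M_A$. Some admissible description is assumed to exist.

Nature draws public bits $\rho_c$, and the designer sends a commitment message. The players report a type profile $t$, and nature draws public bits $\rho_r$. The designer then announces an outcome $o$ and a run message. Each message is checked by a public predicate. A *catalog* has one protocol per specification, and should be:

- *Implementing.* An honest designer who has an admissible $A$, and a proof of admissibility of length at most $L_p$, always passes both checks and announces $M_A(t,\rho_r)$.
- *Committing.* For every designer strategy of complexity at most $B$, there is an admissible $A$, jointly distributed with $\rho_c$ and her commitment-step output, with the following property. For all $t,\rho_r$, the probability that both checks pass and $o\ne M_A(t,\rho_r)$ is at most $\varepsilon$.
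- *Hiding.* A distinguisher of complexity at most $B$ has advantage at most $\varepsilon$ between the commitment steps of any two honest designers. The same holds for full transcripts, for all $t,\rho_r$ on which their outcomes agree.
- *Computationally unobtrusive.* Producing and checking the two messages takes time $\tilde O(L_a+L_p)$ and $\tilde O(R)$, respectively, up to a factor subpolynomial in $B$ and $1/\varepsilon$.

We measure an adversary's complexity by circuit size, counting the bits that it reads and writes. CFG assume that proofs are checked in linear time and that a run has a proof of length $O(R)$. We use this in circuit form (cf. Pippenger and Fischer, 1979): the two statements are checked by circuits constructible in time $\tilde O(L_a+L_p)$ and $\tilde O(R)$.

**Batch arguments.** An *index batch argument* is a non-interactive, publicly verifiable argument that for every $i\in[k]$ there is $w_i$ with $C(i,w_i)=1$. Here $C$ has size at most $n$, and $n\ge\log_2 k$. The setup receives $k$, $n$, and an index $i^*$, and outputs a reference string and a trapdoor. Honest proofs take polynomial time and are always accepted. For polynomially bounded $k,n$, we require:

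- *Index hiding.* Reference strings for different $i^*$ are indistinguishable.
- *Somewhere extraction.* Except with negligible probability, whenever an efficient adversary given the string outputs a circuit $C$ and an accepted proof, an efficient extractor with the trapdoor finds $w$ with $C(i^*,w)=1$.

## 5 General Existence Theorems

All four theorems assume only DDH, as stated in Section 3.1.

**Theorem 5.1.** *There is a dual-mode NIZK for circuit satisfiability. Its reference string has length $\mathrm{poly}(\lambda)$, independent of the circuit $C$. Proving and verifying take time $\tilde O(|C|)\cdot\mathrm{poly}(\lambda)$. It has two variants, which with a uniform reference string satisfy, respectively:*

1. *computational zero knowledge, and computational soundness for circuits chosen after the string;*
2. *statistical zero knowledge, and computational soundness for circuits chosen before the string.*

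The technical core is the following.

**Theorem 5.2.** *For every $\mathsf{TC}^0$ family $F$ and every constant or inverse-polynomial $\delta\in(0,1)$, there are a polynomial $m$ and a hash function on $m$ blocks that $\delta$-decorrelates $F$.*

**Theorem 5.3.** *If $p^2\nmid q-1$, there is an implementing, committing, hiding, and computationally unobtrusive commit-and-run protocol catalog.*

**Theorem 5.4.** *For some constant $\epsilon_0>0$, there is an index batch argument whose setup time, proof length, and verification time are at most $k^{1-\epsilon_0}\mathrm{poly}(\lambda,n)$.*

Kalai et al. (2023) show that, given rate-1 string oblivious transfer, a batch argument with this succinctness can be converted into one with succinctness $\mathrm{poly}(\lambda,n,\log k)$. It then yields SNARGs for deterministic time-$T$ computations with succinctness $\mathrm{poly}(\lambda,\log T)$. DDH implies the required oblivious transfer (Döttling et al., 2019), so both conclusions now hold under polynomially hard DDH.

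We prove Theorem 5.2 in Appendix A, and derive Theorems 5.1, 5.3, and 5.4 in Appendices B, C, and D.

## 6 Discussion

The group in which CFG hide a single price suffices to hide every mechanism, with no player challenges and no idealized hash function. Our results have three limitations.

First, we use the arithmetic of $\mathbb Z_q^*$ through Fact 3.1. We do not obtain NIZK from DDH in an arbitrary group, and in particular not on elliptic curves.

Second, Theorem 5.2 concerns functions that act block by block, with $m$ large relative to the circuit for one block. This suffices for our applications, but Jain and Jin handle general $\mathsf{TC}^0$ functions under their stronger assumption.

Third, each circuit level increases the cost polynomially. The construction is therefore limited to constant depth, and it establishes feasibility rather than practicality.

## Appendix A: Proof of Theorem 5.2

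Arrange the circuit for $F$ in levels $0,\dots,D$, so that each gate reads only the preceding level and level $D$ is the output gate. Let $N$ be an even, polynomially bounded integer exceeding every fan-in. Each gate $w$ then applies a function $\psi_w:\mathbb Z_N\to\{0,1\}$ to the sum of its inputs.

### A.1 One Round of Products

Fix a *window* $T\ge N$ with $T+N\le p$. Let $P$ be a polynomial over $\mathbb Z_q$, with values ordered as the integers $0,\dots,q-1$. For $X\in G$, let $\mathrm{pos}_P(X)$ be the least $j\in\{0,\dots,T-1\}$ that minimizes $P(Xg^j)$.

Call $P$ *good for $X$* if the least minimizer of $P(Xg^j)$ over $j\in\{0,\dots,T+N-1\}$ lies in $\{N,\dots,T-1\}$.

**Lemma A.1.** *If $P$ is good for $X$, then $\mathrm{pos}_P(X)-\mathrm{pos}_P(Xg^z)=z$ for all $0\le z<N$. For fixed $X$, a uniform $P$ of degree less than $T+N$ is good with probability at least $1-4N/T$.*

*Proof.* If $P$ is good, the least minimizer $j^*$ belongs to each set $\{z,\dots,z+T-1\}$. Hence $\mathrm{pos}_P(Xg^z)=j^*-z$.

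The $T+N$ points $Xg^j$ are distinct, so their values under a uniform $P$ are independent and uniform. A given position attains the minimum with probability
$$\frac1q\sum_{v=1}^q\Bigl(\frac vq\Bigr)^{T+N-1}\le\frac1{T+N}+\frac1q\le\frac2T .$$
There are $2N$ excluded positions. ∎

A *round* has some number of *slots*. Slot $k$ has a secret bit $\xi_k$, an exponent $s_k\in\mathbb Z_p$, and a polynomial $P_k$. The round's public key consists of a fresh uniform $g_j\in G$ for each slot $j$, the polynomials, and the matrix
$$E_{k,j}=g_j^{s_k}\ \ (j\ne k),\qquad E_{k,k}=g_k^{s_k}g^{\xi_k}.$$
Given an input $z_k\in\{0,\dots,N-1\}$ for each slot, anyone can compute the digest and public outputs
$$\eta=\prod_jg_j^{z_j},\qquad a_k=-\mathrm{pos}_{P_k}\Bigl(\prod_jE_{k,j}^{z_j}\Bigr).$$
Since $\prod_jE_{k,j}^{z_j}=\eta^{s_k}g^{\xi_kz_k}$, Lemma A.1 gives
$$a_k+\mathrm{pos}_{P_k}(\eta^{s_k})=\xi_kz_k\qquad\text{whenever $P_k$ is good for $\eta^{s_k}$.}\tag{1}$$

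### A.2 Defining the Decoders

Nothing in this subsection depends on $m$. By induction on $\ell$, we define the format of a secret string $\theta_\ell$, a number $\kappa_\ell$, and, for each wire $w$ at level $\ell$, a decoder
$$\beta_w(\theta_\ell,h_\ell)\in\mathbb Z_N,\qquad h_\ell\in G^{\kappa_\ell}.$$
We maintain the following invariant.

> $(\star)$ Both $|\theta_\ell|$ and $\kappa_\ell$ are polynomial in $\lambda$. The value $\beta_w(\theta_\ell,h_\ell)$ is computable in space $O(\log\lambda)$ from $\theta_\ell$, $w$, and a fixed-length string $\omega_\ell$ that is computable from $h_\ell$ in polynomial time.

At level $0$, let $\theta_0=y$ and $\kappa_0=0$. If $w$ carries a bit of $y$, let $\beta_w$ be that bit. If it carries a bit of $x$, let $\beta_w=0$.

For a gate $w$ at level $\ell\ge1$, sum over its input wires to define
$$\bar\beta_w=\sum_{w'\to w}\beta_{w'}(\theta_{\ell-1},h_{\ell-1})\bmod N .$$
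By $(\star)$, this is computable in logarithmic space from $\theta_{\ell-1}$, $w$, the circuit, and $\omega_{\ell-1}$. Fact 3.2 gives a branching program for it that reads $\theta_{\ell-1}$. Its tables $\tau_t^w$ and $\mathrm{out}^w$ are computable from $h_{\ell-1}$. Its length $L_\ell$, width $W_\ell$, and reading order $\iota_\ell$ depend on neither $h_{\ell-1}$ nor $w$.

A *node* of level $\ell$ is a triple $(t,w,v)$, where $t\in[L_\ell]$, $w$ is a level-$\ell$ gate, and $v\in[W_\ell]$. Let $n_\ell$ be the number of nodes. At this level, use the window
$$T_\ell=\lceil32DNn_\ell/\delta\rceil .$$
This is polynomial, so $T_\ell+N\le p$.

Let $\theta_\ell$ consist of $\theta_{\ell-1}$ and, for every node, an exponent $s_{t,w,v}$ and a polynomial $P_{t,w,v}$ of degree less than $T_\ell+N$. Let $h_\ell=(h_{\ell-1},\eta_{\ell,1},\dots,\eta_{\ell,L_\ell})$, so that $\kappa_\ell=\kappa_{\ell-1}+L_\ell$. Define
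$$b_{t,w,v}=\mathrm{pos}_{P_{t,w,v}}\bigl(\eta_{\ell,t}^{\,s_{t,w,v}}\bigr),\qquad
\beta_w(\theta_\ell,h_\ell)=\sum_{t=1}^{L_\ell}b_{t,w,v_{t-1}}\bmod N,\tag{2}$$
where $v_0,\dots,v_{L_\ell}$ is the path of $\theta_{\ell-1}$ in the program for $\bar\beta_w$.

To verify $(\star)$, let $\omega_\ell$ contain the parameters, the programs, the tables $\mathrm{tab}(\eta_{\ell,t})$, and the powers $g^j$ for $j<T_\ell$. A machine follows the path while storing $t$, $v_{t-1}$, and the running sum. It computes each summand by scanning $j<T_\ell$ and storing the best index so far. Each comparison is between two values of the form $P(\eta^sg^j)\bmod q$, and takes logarithmic space by Fact 3.1.

This completes the induction. Since $D$ is constant, $\kappa=\kappa_D$ is polynomial in $\lambda$. We may now choose a polynomial
$$m\ge32\,\delta^{-2}(\kappa\ln p+\lambda+2).\tag{3}$$

### A.3 Defining the Hash Function

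**Key generation.** For each *copy* $i\in[m]$, $\mathrm{Gen}(y)$ independently extends $\theta_0^i=y$ to $\theta_D^i$ with uniform exponents and polynomials.

For each level $\ell\ge1$ and each $t\in[L_\ell]$, it creates one round $(\ell,t)$ with window $T_\ell$. The slots of this round are all triples $(i,w,v)$ with $w$ at level $\ell$ and $v\in[W_\ell]$. Slot $(i,w,v)$ uses the exponent and polynomial of node $(t,w,v)$ in $\theta_\ell^i$. Its secret bit is $\theta_{\ell-1}^i[\iota_\ell(t)]$.

The key $K$ consists of the public keys of all rounds and a uniform $r\in\{0,1\}^m$.

**Evaluation.** On input $\mathbf x$, we compute public shares $\alpha_w^i\in\mathbb Z_N$ level by level. At level $0$, let $\alpha_w^i$ be the corresponding bit of $x_i$, or $0$ if $w$ carries a bit of $y$.

At level $\ell\ge1$, the digests $h_{\ell-1}$ are already known. Compute the branching programs from them, and do the following for all $i,w,v$ simultaneously.

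1. Set $\bar\alpha_w^i=\sum_{w'\to w}\alpha_{w'}^i$, and label the final states by
$$e_{L_\ell}^{i,w}(v)=\psi_w\bigl(\bar\alpha_w^i+\mathrm{out}^w(v)\bigr).$$
2. For $t=L_\ell,\dots,1$, run round $(\ell,t)$, giving slot $(i,w,v)$ the input
$$e_t^{i,w}\bigl(\tau_t^w(v,1)\bigr)-e_t^{i,w}\bigl(\tau_t^w(v,0)\bigr)\bmod N .$$
Record the digest as $\eta_{\ell,t}$. Using the round's public outputs $a_{(i,w,v)}$, set
$$e_{t-1}^{i,w}(v)=e_t^{i,w}\bigl(\tau_t^w(v,0)\bigr)+a_{(i,w,v)}\bmod N .$$
3. Set $\alpha_w^i=e_0^{i,w}(1)$.

With $w^*$ denoting the output gate, let
$$H_K(\mathbf x)_i=\alpha_{w^*}^i+r_i\bmod2 .$$
Evaluation takes polynomial time and is defined for every key.

### A.4 Properties of the Hash Function

Call copy $i$ *good for* $h\in G^\kappa$ if, at every node $(t,w,v)$ of every level $\ell$, its polynomial is good for $\eta_{\ell,t}^{\,s}$, where $s$ is its exponent at that node.

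**Lemma A.2.** *Suppose that evaluation on $\mathbf x$ produces the digests $h$, and that copy $i$ is good for $h$. Then for every wire $w$ at every level $\ell$, the sum $\alpha_w^i+\beta_w(\theta_\ell^i,h_\ell)$ equals, modulo $N$, the value of $w$ in the computation of $F(x_i,y)$.*

*Proof.* The claim holds at level $0$. Take $w$ at level $\ell\ge1$, omit the superscripts $i,w$, and work modulo $N$. Let $v_0,\dots,v_L$ be the path in (2), and let $\xi=\theta_{\ell-1}[\iota_\ell(t)]$. By (1) and step 2,
$$
\begin{aligned}
e_{t-1}(v_{t-1})+b_{t,w,v_{t-1}}
&=e_t(\tau_t(v_{t-1},0))+\xi\cdot\bigl(e_t(\tau_t(v_{t-1},1))-e_t(\tau_t(v_{t-1},0))\bigr)\\
&=e_t(v_t).
\end{aligned}
$$
Summing over $t$ gives
$$\alpha_w+\beta_w=e_L(v_L)=\psi_w(\bar\alpha_w+\bar\beta_w).$$
By induction, $\bar\alpha_w+\bar\beta_w$ is the sum of the inputs of $w$. ∎

**The key is pseudorandom.** In hybrid $\ell$, replace the matrices $E$ at all levels above $\ell$ by uniform matrices. Hybrid $D$ is $\mathrm{Gen}(y)$, and hybrid $0$ is a uniform key.

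Bits of the level-$\ell$ exponents serve as secret bits only at levels above $\ell$. In hybrid $\ell$, these exponents therefore appear only in the factors $g_j^{s_k}$ of their own rounds.

A reduction samples $r$, all polynomials, all strings $\theta_{\ell-1}^i$, and the keys of the other levels. For each level-$\ell$ round, it receives bases $g_j$ and a matrix. The matrices are either all of the form $(g_j^{s_k})$ or all uniform. It multiplies each diagonal entry by the corresponding $g^{\xi_k}$, which it knows. The result is hybrid $\ell$ in the first case and hybrid $\ell-1$ in the second. DDH thus gives property 1 of Definition 4.1.

**No input is correlated.** Fix any $h\in G^\kappa$. By Lemma A.1, each copy fails to be good for $h$ with probability at most
$$\sum_{\ell=1}^Dn_\ell\cdot\frac{4N}{T_\ell}\le\frac\delta8,$$
independently across copies. By Hoeffding's inequality, at most $\delta m/4$ copies fail, except with probability $e^{-\delta^2m/32}$.

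Since $r$ is independent of the secrets, the signs
$$\chi_i(h)=(-1)^{r_i+\beta_{w^*}(\theta_D^i,h)}$$
are independent and uniform. Hence $|\sum_i\chi_i(h)|\le\delta m/2$, except with probability $2e^{-\delta^2m/8}$.

By (3), both conclusions hold for *all* $h\in G^\kappa$, except with probability
$$3p^\kappa e^{-\delta^2m/32}\le2^{-\lambda}.$$
Assume that they do. Take any $\mathbf x$, and let $h$ be its digests. Because $N$ is even, Lemma A.2 gives $(-1)^{H_K(\mathbf x)_i+F(x_i,y)}=\chi_i(h)$ for every good copy. Therefore
$$|\mathrm{corr}(K,\mathbf x,y)|\le\frac\delta2+2\cdot\frac\delta4=\delta .$$
This is property 2, and Theorem 5.2 follows. ∎

## Appendix B: Proof of Theorem 5.1

Let $V=G^2$, and let $\Lambda_s=\{(X,X^s):X\in G\}$. For $c=(X,Y)\in V$, let $\nu_s(c)$ be $0$ if $c\in\Lambda_s$ and $1$ otherwise, and write $\hat c=(\mathrm{tab}(X),Y)$. By Fact 3.1, there is a $\mathsf{TC}^0$ family with
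$$F\bigl((\hat U_0,\hat U_1),s\bigr)=\nu_s(U_0)\oplus\nu_s(U_1).$$
Let $H$ $\frac12$-decorrelate $F$. Verifiers always check group membership, and compute hatted values themselves.

**The reference string.** Let $d=1$ for the first variant and $d=2$ for the second. The string consists of $f_1,\dots,f_d,u\in V$ and a hash key $K$. For $r\in\mathbb Z_p^d$, put $\varphi(r)=\prod_jf_j^{r_j}$.

- In the *sound mode*, draw $s\in\mathbb Z_p$, $f_j\in\Lambda_s$, and $u\in V$ uniformly, and draw $K\sim\mathrm{Gen}(s)$. The trapdoor is $s$.
- In the *hiding mode*, draw $f_j\in V$, $K$, and $\zeta\in\mathbb Z_p^d$ uniformly, and set $u=\varphi(\zeta)$. The trapdoor is $\zeta$.

The sound mode is indistinguishable from uniform: first replace $K$ by a uniform key, and then apply DDH. For $d=1$, the hiding mode is indistinguishable from uniform by DDH. For $d=2$, it is within statistical distance $O(1/p)$ of uniform, since $f_1,f_2$ generate $V$ except with probability $O(1/p)$.

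**Bit proofs.** A commitment to $w\in\{0,1\}$ is $c=u^w\varphi(r)$ with $r$ uniform. Put $c_0=c$ and $c_1=c/u$. Given the opening $(w,r)$, the prover proceeds as follows.

1. For each $i\in[m]$, draw $a_i,z_{i,1-w}\in\mathbb Z_p^d$ and $e_{i,1-w}\in\{0,1\}$ uniformly. Set
$$U_{i,w}=\varphi(a_i),\qquad U_{i,1-w}=\varphi(z_{i,1-w})\,c_{1-w}^{-e_{i,1-w}} .$$
2. Let $x_i=(\hat U_{i,0},\hat U_{i,1})$. Set $e_{i,w}=H_K(\mathbf x)_i\oplus e_{i,1-w}$ and $z_{i,w}=a_i+e_{i,w}r$.
3. Output all triples $(U_{i,b},e_{i,b},z_{i,b})$.

The verifier checks, for all $i$ and $b$, that $e_{i,b}$ is a bit and that
$$e_{i,0}\oplus e_{i,1}=H_K(\mathbf x)_i,\qquad\varphi(z_{i,b})=U_{i,b}\,c_b^{e_{i,b}} .\tag{4}$$
Honest proofs always pass.

**Lemma B.1.**

*(a) If $c_0,c_1\in\mathrm{im}\,\varphi$, the distribution of the bit proof does not depend on the opening used.*

*(b) If $\mathrm{im}\,\varphi\subseteq\Lambda_s$ and $c_0,c_1\notin\Lambda_s$, every accepted bit proof has $\mathrm{corr}(K,\mathbf x,s)=1$.*

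*Proof.* (a) For every opening, the $U_{i,b}$ are independent and uniform in $\mathrm{im}\,\varphi$, and independent of the bits $e_{i,1-w}$. Given all the $U_{i,b}$, the pairs $(e_{i,0},e_{i,1})$ are thus independent and uniform subject to (4). Given these too, the $z_{i,b}$ are independent uniform solutions of (4).

(b) By (4), $U_{i,b}c_b^{e_{i,b}}\in\Lambda_s$. Since $c_b\notin\Lambda_s$, this forces $e_{i,b}=\nu_s(U_{i,b})$. Hence $H_K(\mathbf x)_i=F(x_i,s)$ for all $i$. ∎

**Circuit proofs.** Write the circuit with NAND gates. Bits $w_1,w_2,w_3$ satisfy $w_3=\mathrm{NAND}(w_1,w_2)$ exactly when
$$w_1+w_2+2w_3-2\in\{0,1\},$$
and this remains true modulo $p\ge5$.

The prover commits to every wire, using the fixed commitment $u$ for the output wire. She gives a bit proof for every commitment. For every gate with input commitments $c,c'$ and output commitment $c''$, she also gives a bit proof for $cc'(c'')^2u^{-2}$, whose opening she knows. The verifier checks the output commitment and all bit proofs. Completeness and the efficiency bounds follow.

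**Soundness.** Suppose that $\mathrm{im}\,\varphi\subseteq\Lambda_s$, that $u\notin\Lambda_s$, and that no bit proof within an accepted circuit proof has correlation $1$. The quotient $V/\Lambda_s$ has order $p$ and is generated by $u$. By Lemma B.1(b), every element with a bit proof equals $1$ or $u$ in this quotient. Applying $\nu_s$ to the wire commitments therefore gives bits that respect every gate and have output $1$.

In the sound mode, these hypotheses hold for all accepted proofs, except with probability $1/p+2^{-\lambda}$.

For $d=1$, a uniform string is within distance $1/p$ of a sound-mode string in which $K$ has been replaced by a uniform key. By Lemma 4.1, an efficient adversary then produces a bit proof with correlation $1$ with only negligible probability. This gives soundness for circuits chosen after the string.

For $d=2$, an adversary that proves a fixed unsatisfiable circuit under a uniform string would distinguish that string from the sound mode.

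**Zero knowledge.** In the hiding mode, $u\in\mathrm{im}\,\varphi$. The commitments other than the output are thus independent and uniform in $\mathrm{im}\,\varphi$, whatever the wire values. By Lemma B.1(a), given the commitments, the bit proofs do not depend on the openings.

The simulator commits to $0$ on every non-output wire. Knowing $\zeta$, it can write each element that needs a bit proof as $\varphi(r)$, and it proves using the opening $(0,r)$. This simulation is perfect. With a uniform string, zero knowledge follows from its closeness to the hiding mode, which is computational for $d=1$ and statistical for $d=2$. ∎

## Appendix C: Proof of Theorem 5.3

**Defining the protocol.** For a specification $\sigma$ and a parameter $\lambda$, define $\Pi(\sigma,\lambda)$ as follows. Read $\rho_c$ as a reference string with $d=1$, as in Section 3.1.

The commitment message contains commitments to the bits of $A$, encoded at a fixed length. It also contains a circuit proof that $A$ has a proof of admissibility of length at most $L_p$. The run message is a circuit proof that $A$ outputs $o$ on $(t,\rho_r)$. Both circuit proofs use the same commitments for the wires that carry $A$.

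**Implementing.** This follows from completeness for every reference string.

We claim that for every constant $c$ and all large $\lambda$, the protocol $\Pi(\sigma,\lambda)$ is committing and hiding for *all* $\sigma$ with $B,1/\varepsilon\le\lambda^c$. Otherwise, for infinitely many $\lambda$ there is an attack of size at most $\lambda^c$ whose success probability or advantage exceeds $\lambda^{-c}$. We rule out both kinds of attack.

**Committing.** Write $f_1=(X,Y)$. If $X\ne1$, let $s=\log_XY$, and apply $\nu_s$ to the commitments to the description. Let $A$ be the result if it is admissible. In all other cases, let $A$ be a fixed admissible description. Thus $A$ depends only on $\rho_c$ and the commitment message.

Suppose that both checks pass but $o\ne M_A(t,\rho_r)$. By the soundness argument of Appendix B, either $X=1$, or $u\in\Lambda_s$, or some bit proof has correlation $1$. The first two events have negligible probability.

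For the third, a reduction given uniform $s$ and $K$ draws $f_1\in\Lambda_s$ and $u\in V$, and encodes the reference string as bits $\rho_c$. It runs the designer with $t,\rho_r$ hard-wired, and tests each of her at most $B$ bit proofs. This reduction has size $\mathrm{poly}(\lambda)$, so Lemma 4.1 makes the third probability negligible too.

**Hiding.** The distinguisher reads at most $B$ transcript positions. Each position in a message belongs to a commitment or a bit proof. It can therefore be generated from the reference string and the openings of at most three wires.

With the relevant wire values and public data hard-wired, each of the two experiments is a $\mathrm{poly}(\lambda)$-size circuit whose input is the reference string. Switching to the hiding mode thus changes its acceptance probability negligibly. In that mode the two transcripts are identically distributed, because the circuits being proved are the same and the wire values do not affect the distribution. This applies both to the commitment step and to the full transcript, and proves the claim.

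**Computationally unobtrusive.** Let $\lambda(Z)$ be the least parameter at which the construction is defined and is committing and hiding for all specifications with $B,1/\varepsilon\le Z$. By the claim, $\lambda(Z)$ exists. For each $c$, it is at most $\lceil Z^{1/c}\rceil$ for large $Z$. Hence $\lambda(Z)=Z^{o(1)}$.

The catalog uses $\Pi(\sigma,\lambda(Z))$ with $Z=\max\{B,\lceil1/\varepsilon\rceil\}$. Its overhead $\mathrm{poly}(\lambda(Z))$ is subpolynomial, as required. ∎

## Appendix D: Proof of Theorem 5.4

We use the notation $V$, $\nu_s$, and $\hat c$ from Appendix B. Given a key $(c_j)$ of elements of $V$, the *selection commitment* to a bit vector $z$ is $\mathrm{Com}(z)=\prod_jc_j^{z_j}$. A key that *selects* $j^*$ is drawn using uniform $s$ and $g_j$:
$$c_j=(g_j,g_j^s)\ \ (j\ne j^*),\qquad c_{j^*}=(g_{j^*},g_{j^*}^sg).$$
By DDH, this key is indistinguishable from uniform. It satisfies $\nu_s(\mathrm{Com}(z))=z_{j^*}$.

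### D.1 Sampling from an Adversarial Table

**Lemma D.1.** *For every $\mathsf{TC}^0$ family $F$, there is a polynomial $m$ with the following property. For every $\ell$, there is a keyed function from tables $(X_\rho)_{\rho\in\{0,1\}^\ell}$ to addresses $\rho_1,\dots,\rho_m$, with key length and running time $2^\ell\mathrm{poly}(\lambda)$. Suppose that $\ell=O(\log\lambda)$ and that the key is uniform and independent of $y$. Write $f(X)=(-1)^{F(X,y)}$. Then, except with negligible probability, the table output by an efficient adversary given the key and $y$ satisfies*
$$\Bigl|\frac1m\sum_if(X_{\rho_i})-\frac1{2^\ell}\sum_\rho f(X_\rho)\Bigr|\le\frac\ell\lambda .$$

*Proof.* Define $F'(x',(s,y))$ as follows. The block $x'$ contains one hatted element of $V$ for each bit of a table entry. Apply $\nu_s$ to each, and evaluate $F(\cdot,y)$ on the result. This is a $\mathsf{TC}^0$ family that does not depend on $\ell$. Let $H$, on $m$ blocks, $\frac1\lambda$-decorrelate it.

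We choose the addresses in $\ell$ stages. Each stage has its own uniform hash key and uniform selection key. At stage $j$, let $\pi_i$ be the first $j-1$ bits of $\rho_i$. For each bit position within an entry, commit to that bit across the entries $X_{\pi_i\sigma}$, for $\sigma\in\{0,1\}^{\ell-j+1}$. Let $x_i'$ be the list of these hatted commitments. Compute $e=H(x_1',\dots,x_m')$, and append $e_i$ to $\pi_i$.

Fix $j$ and $\sigma$, and put
$$Z_{j,\sigma}=\frac1m\sum_i(-1)^{e_i}f(X_{\pi_i\sigma}).$$
The event $|Z_{j,\sigma}|>1/\lambda$ can be tested efficiently given $y$. Its probability therefore changes negligibly if the stage-$j$ selection key is drawn to select $\sigma$. After this change, $Z_{j,\sigma}$ is exactly the correlation of $H$ with $F'$. By Lemma 4.1, the event has negligible probability.

Adversaries are non-uniform, so one negligible bound covers all pairs $(j,\sigma)$. There are polynomially many pairs. Hence, except with negligible probability, $|Z_{j,\sigma}|\le1/\lambda$ for all of them.

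Let $\mu_j$ be the average, over $i$, of the mean of $f$ on the entries whose addresses agree with $\rho_i$ in their first $j$ bits. If two halves have means $m_0,m_1$, then choosing half $e$ changes the mean by $(-1)^e(m_0-m_1)/2$. Consequently,
$$\mu_j-\mu_{j-1}=\mathbb E_\sigma\bigl[(-1)^{\sigma_1}Z_{j,\sigma}\bigr].$$
Summing over $j$ gives $|\mu_\ell-\mu_0|\le\ell/\lambda$, which is the claim. ∎

### D.2 The Batch Argument

We use the following form of the PCP theorem.

**Fact D.2** (Ben-Sasson et al., 2006; Dinur, 2007). *There are a constant $\gamma>0$ and a polynomial-time map from circuits $\Phi$ to lists of constraints, each on $O(1)$ bits of a pair $(z,\pi)$, such that:*

- *every satisfying input $z$ of $\Phi$ can be extended in polynomial time to satisfy all constraints;*
- *if $z$ has relative distance at least $\Delta\in(0,1]$ from every satisfying input, then every $\pi$ violates at least a $\gamma\Delta$ fraction of the constraints.*

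**The constraints.** Split $[k]$ into $\lceil k/t\rceil$ blocks of at most $t$ indices, where $t$ is chosen below. Write block numbers with $a=\lceil\log_2k\rceil+1$ bits. Fix a binary code for $tn$-bit messages, of length $n'=O(tn)$, with efficient encoding and efficient correction of a constant fraction $\gamma'\in(0,1)$ of errors.

The circuit $\Phi$ takes an $n'$-bit word and $n'$ copies of a block number. It accepts if the copies agree and the word encodes valid witnesses for all indices in that block. Apply Fact D.2 to $\Phi$. Repeat the constraint list cyclically to a length $2^\ell\le(tn)^{O(1)}$ that depends only on $t$ and $n$. This reduces the violated fraction by at most a factor of two.

Suppose that all copies in an input equal $J$, and that the input is within relative distance $\gamma'/(a+1)$ of a satisfying one. The two then differ in at most $\gamma'n'<n'$ positions. They thus have the same block number, and decoding the word gives valid witnesses for block $J$. It follows that if all copies equal $J$ and decoding does not give such witnesses, then the violated fraction is at least
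$$\frac{\gamma\gamma'}{2(a+1)}.\tag{5}$$

**The protocol.** The reference string contains a selection key that selects the block $J$ containing $i^*$, with trapdoor $s$. It also contains a uniform key for Lemma D.1, for the family $F$ defined next.

The prover forms a matrix with one row $(z,\pi)$ per block, and commits to every column. Let $X_\rho$ consist of the truth table of constraint $\rho$ and the hatted commitments to the columns that it reads. Let $F(X_\rho,s)=1$ exactly when the bits obtained by applying $\nu_s$ violate the constraint. This is a $\mathsf{TC}^0$ family independent of $k$, $n$, and $t$.

The prover applies Lemma D.1 to this table to obtain $\rho_1,\dots,\rho_m$. She sends all commitments, and the full contents of the $O(m)$ columns read by these constraints.

The verifier recomputes the addresses and the commitments to the opened columns. He also recomputes the commitments to the block-number columns, whose contents he knows. He accepts if the commitments match and the $m$ constraints hold in every row.

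**Properties of the protocol.** Completeness is immediate, and index hiding follows from the pseudorandomness of the selection key.

For some constant $c\ge1$, the setup time, proof length, and verification time are at most $(t^c+k/t)\,\mathrm{poly}(\lambda,n)$. Taking $t=\lceil k^{1/(c+1)}\rceil$ gives the stated bound, with $\epsilon_0=1/(c+1)$.

The extractor applies $\nu_s$ to all commitments to obtain a row, and decodes its word. If the verifier accepts, this row has all copies equal to $J$, and it agrees with entry $J$ of every opened column. Hence the sampled mean of $f$ is $1$.

If extraction fails, then by (5) the mean of $f$ over the whole table is at most $1-\gamma\gamma'/(a+1)$. For polynomially bounded $k$ and $n$, both $a$ and $\ell$ are $O(\log\lambda)$. The gap between the two means therefore exceeds $\ell/\lambda$. By Lemma D.1, this happens with negligible probability. ∎
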